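\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sb}{\mathbb S^1}
\newcommand{\Ag}{\mathcal A}
\newcommand{\Dg}{\mathcal D}
\newcommand{\Gg}{\mathcal G}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Two dimensional scattering by polygons]
{Two dimensional scattering by polygons: vertices as point scatterers and $L^p$-boundedness of wave operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet and the Neumann Laplacian outside a planar obstacle. When the obstacle is a non-trapping polygon with no three aligned vertices, in particular when it is any convex polygon, we prove that the wave operators are bounded in $L^p$ for all $1<p<\infty$. The $L^p$-$L^q$ estimates, $1<p,q<\infty$, for functions of the free Laplacian, dispersive estimates among them, therefore hold without loss outside such obstacles.

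When a convex obstacle has a smooth curved arc, the wave operators are unbounded whenever $p\neq2$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $O\subset\R^2$ be the closure of a bounded non-empty Lipschitz open set, and assume that $\Omega=\R^2\setminus O$ is connected. We write $H$ for $-\Delta$ in $L^2(\Omega)$ with the Dirichlet or the Neumann condition, defined by its quadratic form. We set $\sigma=-1$ in the first case and $\sigma=1$ in the second. With $H_0=-\Delta$ in $L^2(\R^2)$ and $Jf=f|_\Omega$, the wave operators are the strong limits
\[
W_\pm=\lim_{t\to\pm\infty}e^{itH}Je^{-itH_0}.
\]
We take the following from classical obstacle scattering (see \cite{Wilcox,DZ}).
\begin{enumerate}
\item $W_\pm$ are unitary from $L^2(\R^2)$ onto $L^2(\Omega)$, $W_+f=\overline{W_-\bar f}$, and
\begin{equation}\label{inter}
\varphi(H)=W_\pm\,\varphi(H_0)\,W_\pm^*
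\end{equation}
for bounded Borel functions $\varphi$.
\item The outgoing resolvent $R(\lam)=(H-\lam^2-i0)^{-1}\colon L^2_{\rm comp}\to H^1_{\rm loc}$ is analytic near $(0,\infty)$. For $\lam>0$ the only outgoing solution of $(H-\lam^2)u=0$ is zero.
\item If $\chi\in C_0^\infty(\R^2)$ equals $1$ near $O$, then
\begin{equation}\label{stat}
W_-f=\frac1{2\pi}\int_{\R^2}\Big((1-\chi)e^{ix\xi}-R(|\xi|)[\Delta,\chi]e^{ix\xi}\Big)\hat f(\xi)\,d\xi .
\end{equation}
\end{enumerate}
Here $\hat f(\xi)=(2\pi)^{-1}\int e^{-ix\xi}f(x)\,dx$. We write $e_t=(\cos t,\sin t)$, $\Sb=\R/2\pi\Z$, $\la x\ra=(1+|x|^2)^{1/2}$, and $\|\cdot\|_p$ for the $L^p$ norm. Constants may depend on $O$ and $p$.

We need some geometry for the first theorem. Suppose that $O$ is \emph{polygonal}, i.e.\ $\pa O$ consists of finitely many disjoint simple closed polygonal curves. Gluing two copies of $\overline\Omega$ along $\pa O$ gives an oriented flat surface $X$ with two Euclidean ends. Each vertex $y$ becomes a cone point, whose angle $L_y$ is twice the angle of $\Omega$ at $y$. We fix a disc $\{|x|<r_0\}$ containing $O$ and let $X_0$ be the part of $X$ over its closure.

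A \emph{geodesic} is an oriented, locally straight path in $X$ which contains no vertex, except possibly as an end point. It projects to a billiard trajectory in $\overline\Omega$. A geodesic from a vertex to a vertex is a \emph{connection}. If a geodesic arrives at $y$ along the ray of polar angle $\theta\in\R/L_y\Z$, its \emph{continuations} are the maximal geodesics which leave $y$ at the angles $\theta\pm\pi$. Our hypotheses are the non-trapping and non-collinearity conditions of Baskin and Wunsch \cite{BW}, in the following form.
\begin{enumerate}
\item[(H1)] The lengths of the geodesics contained in $X_0$ are bounded.
\item[(H2)] No three vertices are collinear in the plane, and no continuation of a connection is a connection.
\end{enumerate}

\begin{theorem}\label{th:1}
Let $O$ be polygonal and satisfy {\rm(H1)} and {\rm(H2)}. Then, for both boundary conditions and all $1<p<\infty$, $W_\pm$ are bounded from $L^p(\R^2)$ to $L^p(\Omega)$ and $W_\pm^*$ are bounded from $L^p(\Omega)$ to $L^p(\R^2)$.
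\end{theorem}

The second theorem shows that the flatness of the sides is essential.

\begin{theorem}\label{th:2}
Let $O$ be convex. Suppose that $\pa O$ is $C^\infty$ near some point, and that its curvature at that point is not zero. Then, for both boundary conditions, $W_\pm$ are unbounded from $L^p(\R^2)$ to $L^p(\Omega)$ whenever $1<p<\infty$ and $p\ne2$.
\end{theorem}

\noindent{\bf Remarks.}

\noindent(1) Every convex polygon satisfies (H1) and (H2). Indeed, a trajectory is reflected at most once, and the only connections are the sides. The two sides at $y$ have polar angles $0$ and $L_y/2\in(\pi,2\pi)$, so that neither side, in either direction, continues a side.

\noindent(2) This settles the question for convex obstacles with piecewise smooth boundary. \emph{For any given $p\in(1,\infty)\setminus\{2\}$, their wave operators are bounded in $L^p$ if and only if the obstacle is a polygon.}

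\noindent(3) Theorem \ref{th:1} allows non-convex and disconnected obstacles. We prove nothing for $p=1,\infty$, or for polygons which violate (H1) or (H2).

\medskip

By \eqref{inter}, Theorem \ref{th:1} transfers estimates from the plane to $\Omega$.

\begin{corollary}\label{cor}
Under the hypotheses of Theorem \ref{th:1}, let $1<p,q<\infty$. There is a constant $C$ such that for all bounded Borel functions $\varphi$
\[
C^{-1}\|\varphi(H_0)\|_{L^p\to L^q}\le\|\varphi(H)\|_{L^p\to L^q}\le C\|\varphi(H_0)\|_{L^p\to L^q}.
\]
In particular,
\begin{equation}\label{disp}
\|e^{-itH}u\|_p\le C|t|^{-(1-2/p)}\|u\|_{p'},\qquad 2\le p<\infty,\quad t\ne0 .
\end{equation}
\end{corollary}

In the same way, the Bochner--Riesz means $(1-H/\Lambda)_+^\delta$ are bounded in $L^p(\Omega)$, uniformly in $\Lambda>0$, for $1<p<\infty$ and $\delta>\max(0,|1-2/p|-1/2)$, by \cite{CS}. By \cite{GWZ}, the local smoothing estimate
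\[
\|(1+H)^{-s/2}e^{it\sqrt H}u\|_{L^p(\Omega\times[1,2])}\le C\|u\|_p
\]
holds for $4\le p<\infty$ and $s>1/2-2/p$.

The $L^p$ theory of wave operators was started by Yajima \cite{Y1,Y2} for potentials. In the plane it now covers point interactions \cite{CMY}, one Aharonov--Bohm pole and other scaling critical fields \cite{FSWZZ,DGZ}, and the endpoint exponents for potentials \cite{CMiY}. Unboundedness for all $p\ne2$ occurs for modified wave operators \cite{HT}. We know of no earlier $L^p$ bound with $p\neq2$ for the wave operators of a planar obstacle.

Outside polygons, the closest results are the resolvent estimate of \cite{BW}, which we use, and the Strichartz estimates of Baskin, Marzuola and Wunsch \cite{BMW}. Fixed time dispersive estimates have been studied on a single flat cone \cite{Ford} and outside strictly convex bodies in dimensions three and higher \cite{IL}. As far as we know, \eqref{disp} was open even outside a triangle.

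Our method comes from the paper of Cornean, Michelangeli and Yajima \cite{CMY}. For finitely many point interactions they express $W_\pm-1$, up to translations, as a sum of products $K\circ(\Gamma^{-1})_{jk}(|D|)$. The operator $K$ describes one centre and is a Hilbert transform in the variable $|x|^2$. The finite matrix $\Gamma(\lam)$ couples the centres. The two factors are estimated separately.

We treat the vertices as centres, with two changes at high energy. The wave operator of a flat cone replaces $K$, and the entries of $\Gamma(\lam)$ are operators on the circle of directions instead of numbers. These entries still define $L^p$-bounded operators which commute with $|D|$. They become small when the waves sent from one vertex to another are cut down to a narrow range of directions. The operator $K$ itself takes care of the low energies and of the error terms.

Some further ingredients are borrowed. Following a wave from vertex to vertex is Keller's geometrical theory of diffraction \cite{Keller}; rigorous versions for fluxes and for cone points are in \cite{St,FHH}. Doubling the domain is used in \cite{BFHM,BW}. The Mellin multipliers in Lemma \ref{lm:cone} are those of the Aharonov--Bohm model, cf.\ \cite{FSWZZ}.

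The paper is arranged as follows.
\begin{itemize}
\item Section \ref{s:2} contains the resolvent bounds and the part of the argument based on $K$.
\item Section \ref{s:3} treats a single vertex.
\item Section \ref{s:4} introduces $\Gamma(\lam)$ and proves Theorem \ref{th:1}.
\item Section \ref{s:5} proves Theorem \ref{th:2}.
\end{itemize}

\section{The small and large $\lam$ behaviour of the resolvent}\label{s:2}

In this section $O$ is as in Theorem \ref{th:1}. We write $R_0(\lam)$ for the free outgoing resolvent and $\Gg_\lam(x)=\frac i4H^{(1)}_0(\lam|x|)$ for its kernel.

\subsection{Stationary representation of the wave operators}
Put $j_\nu(z)=2\pi e^{-i\pi\nu/2}J_\nu(z)$. For $b=\sum b_ne^{int}\in L^2(\Sb)$ and $x=re_\theta$, define
\begin{align*}
E_0(\lam)b&=\int_{\Sb}e^{-i\lam x\cdot e_t}b(t)\,dt=\sum_{n\in\Z}b_nj_{|n|}(\lam r)e^{in\theta},\\
E(\lam)b&=(1-\chi)E_0(\lam)b-R(\lam)[\Delta,\chi]E_0(\lam)b .
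\end{align*}
A function $u$, piecewise $C^1$ near infinity in the plane or in a flat cone, has \emph{incoming pattern} $b$ if
\[
\lim_{s\to\infty}\frac1s\int_{s<r<2s}\Big|(\pa_r-i\lam)\Big(u-\Big(\frac{2\pi i}{\lam r}\Big)^{1/2}e^{-i\lam r}b(\theta)\Big)\Big|^2dx=0,
\]
the derivative being taken piecewise. Recall that
\begin{equation}\label{bessel}
\begin{gathered}
j_\nu(z)=(2\pi i/z)^{1/2}\big(e^{-iz}-ie^{-i\pi\nu}e^{iz}\big)+O_\nu(z^{-3/2}),\\
\int_0^s\big(J_\nu^2+J_\nu'^2+\nu^2z^{-2}J_\nu^2\big)z\,dz\le Cs\qquad(\nu\ge0,\ s\ge1).
\end{gathered}
\end{equation}
The first formula may be differentiated. It shows that $E_0(\lam)b$ has pattern $b$ when $b$ is a trigonometric polynomial, and the second formula extends this to $b\in L^2$.

If $F$ decays rapidly, then $R(\lam)F$ has pattern $0$. A solution of $(H-\lam^2)u=0$ with pattern $0$ is outgoing, as one sees by expanding it in Hankel functions, so it vanishes. Hence \emph{$E(\lam)b$ is the unique solution with pattern $b$}. For functions with $\int_{s<r<2s}|\nabla u|^2=O(s)$, having pattern $0$ is invariant under Euclidean motions.

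Let $\Dg$ be the set of $f\in L^2(\R^2)$ such that $\hat f$ has compact support in $\R^2\setminus\{0\}$. Put $b_f(\lam)(t)=\hat f(-\lam e_t)$. For a locally bounded measurable family $U(\lam)\colon L^2(\Sb)\to L^2_{\rm loc}$ we set
\[
[U]f=\frac1{2\pi}\int_0^\infty U(\lam)b_f(\lam)\,\lam\,d\lam,\qquad f\in\Dg .
\]
Then $[E_0]=1$, and \eqref{stat} says that $W_-=[E]$.

We call $U$ \emph{$p$-bounded} if $\|[U]f\|_p\le C\|f\|_p$ on $\Dg\cap L^p$. By mollifying $\hat f$ and taking Fej\'er means in the angle, it is enough to check this for Schwartz functions in $\Dg$ with finitely many angular modes.

If $B(\lam)$ is a bounded family of operators on $L^2(\Sb)$, then $[UB]=[U][E_0B]$. We put
\[
\|B\|_{(p)}=\|[E_0B]\|_{L^p\to L^p}.
\]
This norm is submultiplicative, and $\|B\|_{(2)}={\rm ess\,sup}_\lam\|B(\lam)\|$. If $U$ is $p$-bounded and $\|B\|_{(p)}<\infty$, then $UB$ is $p$-bounded.

\begin{lemma}\label{lm:alg}
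For $1<p<\infty$ the following operators on $L^2(\Sb)$ have finite norm $\|\cdot\|_{(p)}$.
\begin{enumerate}
\item Rotations, and multiplication by $e^{i\lam z\cdot e_t}$ with $z\in\R^2$. The norm is $1$.
\item Multiplication by a function $m(t)$ of bounded variation. The norm is at most $C_p(\|m\|_\infty+{\rm Var}\,m)$.
\item The Riesz projection, and integral operators with smooth kernels.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $[E_0B]$ is a rotation or a translation. The indicator of an arc of length less than $\pi$ gives a product of two half-plane multipliers, and (2) follows by superposition.

The Riesz projection and the mean over $\Sb$ commute with the Fourier transform. Thus $[E_0B]$ is the same operator acting on each circle $|x|=r$, and it is bounded in $L^p$. Finally, expand a smooth kernel in a double Fourier series. Each term is the mean composed with two multipliers of type (2).
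\end{proof}

\subsection{Bounds on the resolvent}
Let $\ell(\lam)=1$ in the Dirichlet case and $\ell(\lam)=1+\log_+(1/\lam)$ in the Neumann case.

\begin{lemma}\label{lm:res}
Let $s\geq r_0$ and $\Omega_s=\Omega\cap\{|x|<s\}$. For $F$ supported in $\overline{\Omega_s}$, $k\ge0$ and $\lam>0$,
\[
\|(\lam\pa_\lam)^kR(\lam)F\|_{H^1(\Omega_s)}\le C_{k,s}\,\ell(\lam)\la\lam\ra^k\|F\|_2 .
\]
\end{lemma}

\begin{proof}
On compact subsets of $(0,\infty)$ this is fact (2) of the introduction.

For large $\lam$ we use the main result of \cite{BW}, as applied there to polygons. Under (H1) and (H2), for either boundary condition, the cut-off resolvent is holomorphic in a region ${\rm Re}\,\lam>1/\delta$, ${\rm Im}\,\lam>-\delta\log{\rm Re}\,\lam$, and its $L^2$ norm is at most $C|\lam|^{-1}e^{C|{\rm Im}\,\lam|}$ there. The local energy identity gives a bounded $L^2\to H^1$ norm for $|{\rm Im}\,\lam|\le1$. Cauchy's formula gives the derivatives.

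For small $\lam$ much more is known \cite{CD}, but the bound we need has a short proof. Let $\mathcal V$ be $H^1(\Omega_s)$, with zero trace on $\pa O$ in the Dirichlet case. Let $v_m$ be the Fourier coefficients of $v\in\mathcal V$ on $|x|=s$. The function $v=R(\lam)F$ solves $Q_\lam(v,w)=\int F\bar w$ for all $w\in\mathcal V$, where
\[
Q_\lam(v,w)=\int_{\Omega_s}(\nabla v\cdot\nabla\bar w-\lam^2v\bar w)+2\pi\sum_{m\in\Z}\Lambda_{|m|}(\lam s)v_m\bar w_m,\qquad
\Lambda_m(z)=-z\frac{H_m^{(1)\prime}(z)}{H^{(1)}_m(z)} .
\]
Let $z$ be small with $|\arg z|<\pi/4$. For $m\geq1$ we have $\Lambda_m=m-t_m$, where $t_m=zH^{(1)}_{m-1}/H^{(1)}_m$. Since $t_1=O(z^2\log z)$ and $t_{m+1}=z^2/(2m-t_m)$, induction gives $|t_m|\le|z|$. Also $\Lambda_0(z)=(1+o(1))/\log(1/|z|)$. Hence
\[
{\rm Re}\,Q_\lam(v,v)\ge\|\nabla v\|_2^2+\frac{c}{\log(1/|\lam|)}|v_0|^2-C|\lam|\|v\|_{H^1}^2\ge \frac{c}{\ell(|\lam|)}\|v\|_{H^1}^2
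\]
by Poincar\'e's inequality. The inverse of $Q_\lam$ is therefore holomorphic and $O(\ell(|\lam|))$ for small $\lam$ in the sector $|\arg\lam|<\pi/4$. Cauchy's formula completes the proof.
\end{proof}

\subsection{Localized sources}
We use Lemma 4.4 of \cite{CMY}, which states that
\begin{equation}\label{K}
Kf(x)=\frac1{2\pi}\int_{\R^2}\Gg_{|\xi|}(x)\hat f(\xi)\,d\xi\quad\mbox{is bounded in }L^p(\R^2),\quad 1<p<\infty .
\end{equation}
(Our $K$ differs from theirs by a constant and a complex conjugation.)

Let $I$ be a compact interval of length at most $2\pi$. A kernel $F(x,\lam,t)$ on $\Omega\times(0,\infty)\times I$ is \emph{localized} if
\[
|\pa_t^m(\lam\pa_\lam)^kF|\le C_{k,n}\,\ell(\lam)^{-1}\la\lam\ra^{-n}\la x\ra^{-n},\qquad m\le1,\quad k,n\ge0,
\]
and if, for some $s$, $F=0$ whenever $\lam\le1$ and $|x|\ge s$. We write $F(\lam)b=\int_IF(\cdot,\lam,t)b(t)\,dt$.

\begin{lemma}\label{lm:loc}
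If $F$ is localized, then $F(\lam)$ and $R(\lam)F(\lam)$ are $p$-bounded for $1<p<\infty$.
\end{lemma}

\begin{proof}
If $I=[t_0,t_1]$, write $F(t)=F(t_0)+\int_I1_{(t',t_1)}(t)\,\pa_tF(t')\,dt'$. By Lemma \ref{lm:alg}(2) we may then assume that $F$ does not depend on $t$ and that $I=\Sb$. We have to bound
\[
T_vf=\frac1{2\pi}\int v(\cdot,|\xi|)\hat f(\xi)\,d\xi
\]
for $v=F$ and for $v=RF$. We use two criteria.

(a) Suppose that $\|(\lam\pa_\lam)^kv(\cdot,\lam)\|_p\le C\la\lam\ra^{-3}$ for $k\le3$. A dyadic decomposition in $\xi$ shows that the kernel of $T_v$ satisfies
\[
\|T_v(\cdot,y)\|_p\le C\sum_{j\in\Z}4^j\la2^j\ra^{-3}\la2^jy\ra^{-3}\le C\la y\ra^{-2}.
\]
This function is in $L^{p'}$, so $T_v$ is bounded.

(b) Suppose that $v=R_0(\lam)G$, where $|(\lam\pa_\lam)^kG(z,\lam)|\le C\la z\ra^{-3}$ for $k\le2$. Then
\[
T_vf(x)=\int_{\R^2}\big(K\circ G(z,|D|)f\big)(x-z)\,dz,
\]
which is the factorization of \cite{CMY}. Thus $T_v$ is bounded, by \eqref{K} and the theorems of Mikhlin and Minkowski.

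Criterion (a) covers $v=F$. Next let $v=RF$, with $F$ supported in a fixed disc. Take $\chi=1$ near this disc and near $O$. By Lemma \ref{lm:res} and Sobolev's inequality, (a) applies to $\chi v$. Moreover $(1-\chi)v=R_0(\lam)[\Delta,\chi]v$. Near the support of $\nabla\chi$ the function $v$ solves the homogeneous Helmholtz equation. Interior estimates therefore turn Lemma \ref{lm:res} into pointwise bounds on $(\lam\pa_\lam)^k[\Delta,\chi]v$, and (b) applies.

After subtracting a compactly supported part, it remains to treat the case where $F=0$ for $\lam\le1$. Extend $F$ by zero to $O$. Then
\[
RF=(1-\chi)R_0F+R\big(\chi F-[\Delta,\chi]R_0F\big).
\]
The first term is covered by (b). For $\lam\ge1$ and $m\le1$ we have $|(\lam\pa_\lam)^k\nabla^m\Gg_\lam(x)|\le C\lam^{k+1}(|x|^{-1}+|x|^k)$. Hence the source in the second term is localized and compactly supported, which is the case just treated.
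\end{proof}

\section{The one vertex problem}\label{s:3}

Let $C_L=(0,\infty)\times\R/L\Z$ be the flat cone of angle $L>0$. We identify $L^2(\Sb)$ with $L^2(-\pi,\pi)$ and extend its elements by zero to $\R$. For such a function $a$ write
\[
\tilde a(t)=\sum_{k\in\Z}a(t-kL)=\sum_{\mu\in(2\pi/L)\Z}\tilde a_\mu e^{i\mu t},
\]
and define on $C_L$
\begin{align*}
E^L(\lam)a&=\sum_\mu\tilde a_\mu\,j_{|\mu|}(\lam r)e^{i\mu\theta},\\
G^L(\lam)a&=\sum_{k:\,|\theta-kL|<\pi}\big(E_0(\lam)a\big)(r,\theta-kL),\qquad D^L=E^L-G^L .
\end{align*}
The function $E^La$ solves the Helmholtz equation on $C_L$. It is locally $H^1$ and a weak solution also at the apex. The function $G^La$ is the free wave, cut along the half-line $\theta=\pm\pi$ and wrapped around the cone. Both have incoming pattern $\tilde a$, by \eqref{bessel}. Their difference $D^La$, the wave emitted by the vertex, has pattern $0$. It is a smooth solution away from the apex and the rays $\theta=\pm\pi$.

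\subsection{The wave operator of a cone}

\begin{lemma}\label{lm:cone}
$E^L$, $G^L$ and $D^L$ are $p$-bounded, with values in $L^p(C_L)$, for $1<p<\infty$.
\end{lemma}

\begin{proof}
This is clear for $G^L$, since $[E_0]=1$. To treat $E^L$, put
\[
A_\eta(\lam)a=\sum_{n\in\Z}a_nj_{|n+\eta|}(\lam r)e^{in\theta},\qquad0\le\eta\le1 .
\]
We first show that $\eta\mapsto[A_\eta]$ is smooth with values in the bounded operators on $L^p(\R^2)$.

For $0<{\rm Re}\,s<1/2$, Weber's integral \cite[\S13.24]{Watson} reads
\[
\int_0^\infty z^{s-1}j_\nu(z)\,dz=2^s\pi\gamma_\nu(s),\qquad
\gamma_\nu(s)=e^{-i\pi\nu/2}\frac{\Gamma((\nu+s)/2)}{\Gamma((\nu+2-s)/2)} .
\]
Suppose that $b_f(\lam)=\beta(\lam)e^{int}$ with $\beta\in C_0^\infty(0,\infty)$. The radial parts of $f$ and $[A_\eta]f$ are bounded and rapidly decreasing, so their Mellin transforms are holomorphic for ${\rm Re}\,s>0$. The second transform is the first multiplied by
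\[
m_\eta(n,s)=\gamma_{|n+\eta|}(s)/\gamma_{|n|}(s).
\]
The map $f\mapsto r^{2/p}f$ is an isometry onto $L^p(\Sb\times\R)$ in the variables $(\theta,\log r)$. It turns $[A_\eta]$ into the Fourier multiplier $m_\eta(n,s)$ with $s=2/p+i\tau$. With $\psi=\Gamma'/\Gamma$ we have
\[
q(\nu,\tau):=\pa_\nu\log\gamma_\nu(s)=-\frac{i\pi}2+\frac12\psi\Big(\frac{\nu+s}2\Big)-\frac12\psi\Big(\frac{\nu+2-s}2\Big).
\]
For $\nu\ge0$ both arguments lie in a half-plane ${\rm Re}\,z\ge c_p>0$, and their moduli are comparable to $1+\nu+|\tau|$. In that half-plane $\psi(z)=\log z+O(1)$ and $\psi^{(k)}(z)=O(|z|^{-k})$ for $k\geq1$. Hence
\[
|\pa_\nu^k\pa_\tau^lq|\le C_{k,l}(1+\nu+|\tau|)^{-k-l},\qquad k,l\ge0 .
\]
Now $m_\eta=\exp\int_0^\eta q(n+u,\tau)\,du$ for $n\ge0$, and $m_\eta=\exp(-\int_0^\eta q(|n|-u,\tau)\,du)$ for $n\le-1$. So $m_\eta$ and each of its $\eta$-derivatives satisfy the conditions of the Marcinkiewicz multiplier theorem on $\Z\times\R$ (cf.\ \cite[Ch.~IV]{Stein}), uniformly in $\eta$. This proves the claim.

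Next put $a^\sharp(\mu)=\int a(t)e^{-i\mu t}dt$ and
\[
V(\lam)a(r,\theta)=\frac1{2\pi}\int_\R a^\sharp(\mu)j_{|\mu|}(\lam r)e^{i\mu\theta}d\mu,\qquad\theta\in\R .
\]
The function $a^\sharp(\mu)j_{|\mu|}(\lam r)$ is continuous, piecewise smooth and rapidly decreasing in $\mu$. Poisson's formula gives $E^La=\sum_kVa(r,\theta+kL)$. Writing $\mu=n+\eta$ we find, for $|\theta|<\pi$ and $l\in\Z$,
\[
Va(r,\theta+2\pi l)=\int_0^1e^{2\pi il\eta}Z_\eta a\,d\eta,\qquad Z_\eta a=e^{i\eta\theta}A_\eta(e^{-i\eta t}a).
\]
By the first step and Lemma \ref{lm:alg}(2), $[Z_\eta]$ is smooth in $\eta$ in the operator norm of $L^p$. Also $Z_0=Z_1$. Two integrations by parts show that the $L^p$ norm of $[V]f$ over $|\theta-2\pi l|<\pi$ is at most $C\la l\ra^{-2}\|f\|_p$. Summation over $k$ proves the lemma.
\end{proof}

\subsection{The emitted wave near a ray}
Near a given ray, $D^La$ is a free wave up to a negligible error. That free wave contains only directions close to the ray, and its density is obtained from $a$ by operations listed in Lemma \ref{lm:alg}.

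\begin{lemma}\label{lm:ray}
Let $\theta_0\notin\pm\pi+L\Z$, $0<\ep<\min(L,1)/20$ and $I=(-3\ep,3\ep)$. There are $\ep'>0$ and an operator $S$ on $L^2(I)$, both independent of $\lam$, such that for $a\in L^2(I)$ and $|\theta|\le\ep'$
\begin{equation}\label{ray}
D^L(\lam)a(r,\theta_0+\theta)=\int_Ie^{i\lam r\cos(\theta-t)}(Sa)(t)\,dt+\int_I\rho(\lam r,\theta,t)a(t)\,dt .
\end{equation}
The function $\rho(z,\theta,t)$ is smooth for $z>0$, and all its derivatives are $O(z^{-n})$ for every $n$ as $z\to\infty$. For $1<p<\infty$ we have $\|S\|_{(p)}<\infty$. Moreover, $\|S\|_{(p)}\to0$ as $\ep\to0$ with $L$ and $\theta_0$ fixed.
\end{lemma}

\begin{proof}
Choose $\phi\in C_0^\infty(\R)$ with total variation $2$, equal to $1$ on $[-\pi-2\ep,\pi-3\ep]$ and supported in $[-\pi-3\ep,\pi-2\ep]$. For $\mu\ge0$, $z>0$ and $|\theta|\le\ep$, the Schl\"afli--Sommerfeld integral \cite[\S6.2]{Watson} gives
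\[
j_\mu(z)e^{i\mu\theta}=\int_{\mathcal C}e^{i\Psi(t)}dt,\qquad\Psi(t)=-z\cos(t-\theta)+\mu t .
\]
The contour $\mathcal C$ descends vertically from $i\infty$ to $-\pi-4\ep$, follows the real axis to $\pi-\frac32\ep$, and then ascends vertically.

Extend $\phi$ by zero to the vertical parts. On the support of $1-\phi$ in $\mathcal C$ we have $\sin({\rm Re}\,t-\theta)\ge c>0$. Consequently
\[
{\rm Re}\,\Psi'\ge c(z\cosh{\rm Im}\,t+\mu),\qquad|e^{i\Psi}|\le e^{-cz\sinh{\rm Im}\,t}
\]
there, while the higher derivatives of $\Psi$ are $O(z\cosh{\rm Im}\,t)$. Integrate by parts along $\mathcal C$. The corners contribute nothing, because $1-\phi=1$ near them. We obtain
\begin{equation}\label{cut}
j_\mu(z)e^{i\mu\theta}=\int_\R\phi(t)e^{-iz\cos(t-\theta)}e^{i\mu t}dt+\rho_\mu(z,\theta),
\end{equation}
where all derivatives of $\rho_\mu$ in $(z,\theta)$ are $O((z+\mu)^{-n})$ for every $n$, when $z$ is bounded away from $0$. For $\mu<0$ the same holds with $j_{|\mu|}$ on the left and $\phi(-t)$ in place of $\phi(t)$.

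Put $t_k=kL-\theta_0$, so that $|t_k|\ne\pi$. Write
\[
\tilde a(\theta_0+t)=\sum_ka(t-t_k)=\beta_+(t)+\beta_-(t),
\]
where $\beta_+$ contains the frequencies $\mu\ge0$ and $\beta_-$ the others. Take $\ep'\le\ep$ smaller than all the distances from the $t_k$ to $\pm\pi$. Sum \eqref{cut} against the Fourier coefficients and subtract $G^La$. The terms $\rho_\mu$ give the last integral in \eqref{ray}. The other terms give $\int_\R e^{-i\lam r\cos(t-\theta)}g(t)\,dt$, where
\[
g(t)=\phi(t)\beta_+(t)+\phi(-t)\beta_-(t)-\sum_{|t_k|<\pi}a(t-t_k).
\]
For $|t|\ge\pi+3\ep$ all terms vanish. For $|t|\le\pi-3\ep$ both cut-offs equal $1$, so that $g(t)=\sum_{|t_k|>\pi}a(t-t_k)=0$. Hence \eqref{ray} holds with
\[
(Sa)(t)=g(\pi+t)+g(-\pi+t),\qquad t\in I .
\]

We now estimate $S$. For $t\in I$,
\[
\beta_+(\pm\pi+t)=\int_Ik_L(t-t'+\theta_0\pm\pi)a(t')\,dt',\qquad k_L(u)=\frac{1}{L\,(1-e^{2\pi i(u+i0)/L})}.
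\]
The argument of $k_L$ ranges over an interval which contains at most one point of $L\Z$. Near $0$ the difference $k_L-k_{2\pi}$ is smooth, and $k_{2\pi}$ is the kernel of the Riesz projection on $\Sb$. Therefore $S$ is a finite sum of products of operators from Lemma \ref{lm:alg}, and $\|S\|_{(p)}<\infty$.

Finally let $\ep\to0$. Once all $t_k$ are at distance more than $7\ep$ from $\pm\pi$, the translates of $a$ vanish on $\pm\pi+I$, and
\[
(Sa)(t)=\sum_\pm\big(\phi(\pm\pi+t)-\phi(\mp\pi-t)\big)\int_Ik_L(t-t'+\theta_0\pm\pi)a(t')\,dt' .
\]
The two kernels are smooth on a square about $(0,0)$ which does not depend on $\ep$, and the cut-offs have uniformly bounded variation. Thus $\|S\|_{(q)}\le C_q$ for all $1<q<\infty$, uniformly in $\ep$. The Hilbert--Schmidt norm gives $\|S\|_{(2)}\le C\ep$. Interpolation gives $\|S\|_{(p)}\to0$.
\end{proof}

\section{Proof of Theorem \ref{th:1}}\label{s:4}

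By conjugation and duality it is enough to show that $E(\lam)$ is $p$-bounded for each $1<p<\infty$. We fix $p$. We also fix $\psi_0\in C_0^\infty(\R)$ with $\psi_0=1$ on $[0,1]$, and put $\psi_1=1-\psi_0$.

\subsection{Low energy estimate}
Let $\delta=(1+\sigma)/2$ and
\[
F(x,\lam,t)=\delta\lam^2\chi-[\Delta,\chi]\big(e^{-i\lam x\cdot e_t}-\delta\big).
\]
By uniqueness,
\[
E(\lam)b=(1-\chi)E_0(\lam)b+\delta\chi\int_{\Sb}b\,dt+R(\lam)F(\lam)b .
\]
In the Neumann case $F$ and its derivatives $\pa_t^m(\lam\pa_\lam)^kF$ are $O(\lam)$ as $\lam\to0$. So $\psi_0(\lam)F$ is localized in both cases. After multiplication by $\psi_0(\lam)$, the first two terms give $(1-\chi)\psi_0(|D|)f$ and $\delta\chi\,(\psi_0(|D|)f)(0)$, which are bounded in $L^p$ by $C\|f\|_p$. Lemma \ref{lm:loc} now shows that $\psi_0E$ is $p$-bounded.

\subsection{The surfaces swept by geodesics}
A geodesic which leaves $X_0$ never returns. By (H1), a geodesic extended forward as far as possible either ends at a vertex or goes to infinity. By (H2), the continuations of a connection go to infinity.

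Fix a vertex $y$ and consider the geodesics leaving it. If one of them goes to infinity, so do those with nearby initial angle. If one of them is a connection, those with a slightly different angle pass its end point on one side and then follow one of its continuations, so they also go to infinity. By compactness, the set $\Ag_1$ of all connections is finite.

For $\beta\in\Ag_1$ let $\theta_\beta'$ be its initial angle and $d_\beta$ its length. Let $\Sigma_y$ be the cone $C_{L_y}$ with the \emph{slits} $\{\theta=\theta'_\beta,\ r\ge d_\beta\}$ removed, where $\beta$ runs over the connections leaving $y$. Let $\Phi_y(r,\theta)$ be the point at length $r$ on the geodesic which leaves $y$ at the angle $\theta$. Then $\Phi_y\colon\Sigma_y\to X$ is a local isometry.

Call $\omega\in\Sb$ \emph{generic} if no continuation of a connection goes to infinity in the direction $e_\omega$ in the first copy of $\Omega$. This excludes finitely many directions. Fix a generic $\omega$ and consider the geodesics which come in from infinity in the first copy, moving in the direction $-e_\omega$. If one of them ends at a vertex, then none of its continuations is a connection, as we see by reversing the orientation. The preceding argument shows that only finitely many of them end at a vertex. We denote the set of these by $\Ag_0$.

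Following these geodesics gives a local isometry $\Phi_0\colon\Sigma_0\to X$. Here $\Sigma_0$ is the plane with one closed half-line of direction $-e_\omega$ removed for each element of $\Ag_0$. The map $\Phi_0$ is the identity into the first copy of $\Omega$ on the sets $\{x\cdot e_\omega>r_0\}$ and $\{|x\wedge e_\omega|>r_0\}$.

The slits of all these surfaces are thus indexed by $\Ag=\Ag_0\cup\Ag_1$. The geodesic $\alpha\in\Ag$ arrives at a vertex $y_\alpha$ along a ray, whose angle we call $\theta_\alpha$. All angles follow the orientation of $X$. We need two properties of the pairs $(\Sigma,\Phi)$, both immediate from the construction.
\begin{enumerate}
\item[(G1)] Let $\alpha$ be a slit of $\Sigma$. Use polar coordinates $(r,t)$, $|t|<\pi$, about its tip, such that its two sides are $t=\pm\pi$. Then $\Phi(r,t)=\Phi_{y_\alpha}(r,\theta_\alpha+t)$ near the slit, tip included. The rays $\theta=\theta_\alpha\pm\pi$ contain no slit of $\Sigma_{y_\alpha}$.
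\item[(G2)] Outside a bounded set, $\Sigma$ is a finite union of pieces on each of which $\Phi$ is a Euclidean motion into one of the ends of $X$.
\end{enumerate}
By these properties and compactness, the number of preimages of a point under $\Phi$ is bounded. Therefore
\[
\Phi_*w(x)=\sum_{\Phi(z)=x}w(z)
\]
defines a bounded map from $L^p(\Sigma)$ to $L^p(X)$. By (G2), $\Phi_*$ sends the waves with incoming pattern $0$ considered below to functions with pattern $0$ in both ends.

\subsection{The matrix $\Gamma(\lam)$}
Let $\ep$ be small and $I=(-3\ep,3\ep)$. Let $b\in L^2(\Sb)$ be supported in $\omega+I$. To each $\alpha\in\Ag$ we shall attach a density $a_\alpha\in L^2(I)$. It determines a free wave in the coordinates of (G1), and an emitted wave on the cone at $y_\alpha$:
\[
h_\alpha=\big(E_0(\lam)a_\alpha\big)(r,t),\qquad w_\alpha=\big(D^{L}(\lam)a_\alpha\big)(r,\theta-\theta_\alpha),\quad L=L_{y_\alpha}.
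\]
We put $w_y=\sum_{y_\alpha=y}w_\alpha$.

For $\alpha\in\Ag_0$, with tip $z_\alpha\in\R^2$, we set
\begin{equation}\label{a0}
a_\alpha(t)=e^{-i\lam z_\alpha\cdot e_{\omega+t}}b(\omega+t).
\end{equation}
Then $E_0(\lam)b=h_\alpha$.

Now let $\beta\in\Ag_1$ leave the vertex $y$, and let $\alpha\in\Ag$ satisfy $y_\alpha=y$. By (G1), Lemma \ref{lm:ray} applies with $L=L_y$ and $\theta_0=\theta'_\beta-\theta_\alpha$. Denote the resulting operator by $S_{\beta\alpha}$ and put
\[
T_{\beta\alpha}(\lam)=e^{i\lam d_\beta\cos t}S_{\beta\alpha}.
\]
If $\beta$ does not leave $y_\alpha$, put $T_{\beta\alpha}=0$. When the origin is moved to the tip of the slit $\beta$, the first term on the right of \eqref{ray} becomes $E_0(\lam)T_{\beta\alpha}(\lam)a$ in the coordinates of (G1). We therefore require
\begin{equation}\label{system}
a_\beta=\sum_{\alpha\in\Ag}T_{\beta\alpha}(\lam)a_\alpha,\qquad\beta\in\Ag_1 .
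\end{equation}
The matrix of this system is
\[
\Gamma(\lam)=\big(\delta_{\beta\alpha}-T_{\beta\alpha}(\lam)\big)_{\beta,\alpha\in\Ag_1},
\]
and it does not depend on $\omega$.

\begin{lemma}\label{lm:gamma}
There is $\ep>0$, depending only on $O$ and $p$, with the following property. For every generic $\omega$, the equations \eqref{a0}, \eqref{system} have a solution $a_\alpha=B_\alpha(\lam)b$ such that $\|B_\alpha\|_{(p)}+\|B_\alpha\|_{(2)}<\infty$ for all $\alpha\in\Ag$.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:alg}(1), $T_{\beta\alpha}$ and $S_{\beta\alpha}$ have the same norms. For $\alpha,\beta\in\Ag_1$ only finitely many pairs $(L,\theta_0)$ occur. By Lemma \ref{lm:ray} we can choose $\ep$ so that all these entries have norms $\|\cdot\|_{(p)}$ and $\|\cdot\|_{(2)}$ less than $1/(2\#\Ag_1)$. The Neumann series for $\Gamma(\lam)^{-1}$ then converges in both norms. The entries with $\alpha\in\Ag_0$ and the maps \eqref{a0} have finite norms, by Lemmas \ref{lm:ray} and \ref{lm:alg}.
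\end{proof}

\subsection{An approximate solution}
We fix $\ep$ and the $a_\alpha$ as in Lemma \ref{lm:gamma}. Let $\beta\in\Ag_1$ leave $y$. By \eqref{ray} and \eqref{system}, in a narrow sector $|\theta-\theta_\beta'|\le\ep'$ of the cone at $y$ we have
\begin{equation}\label{err}
w_y=h_\beta+\mathcal E_\beta,\qquad \mathcal E_\beta=\sum_{y_\alpha=y}\int_I\rho_{\beta\alpha}(\lam r,\theta-\theta'_\beta,t)a_\alpha(t)\,dt .
\end{equation}
We take $\ep'$ so small that these sectors are disjoint and contain none of the rays $\theta_\alpha\pm\pi$. In its sector $\mathcal E_\beta$ solves the Helmholtz equation, since $w_y$ and $h_\beta$ do.

Choose $\zeta_\beta=\zeta_1(r)\zeta_2(\theta)$ smooth, supported in the part $r\ge d_\beta/2$ of the sector, and equal to $1$ near the slit $\beta$. Define on $X$
\begin{align*}
U(\lam)b&=\Phi_{0*}E_0(\lam)b+\sum_y\Phi_{y*}\Big(w_y-\sum_{\beta\ {\rm leaves}\ y}\zeta_\beta\mathcal E_\beta\Big),\\
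N(\lam)b&=\sum_y\sum_{\beta\ {\rm leaves}\ y}\Phi_{y*}\big([\Delta,\zeta_\beta]\mathcal E_\beta\big).
\end{align*}

\begin{lemma}\label{lm:U}
The function $U(\lam)b$ belongs to $H^1_{\rm loc}(X)$ and satisfies
\[
(-\Delta-\lam^2)U(\lam)b=N(\lam)b
\]
weakly on all of $X$. Its incoming pattern is $b$ in the first end and $0$ in the second.
\end{lemma}

\begin{proof}
The function which is pushed forward from the surface containing the slit $\alpha$ equals $h_\alpha$ near that slit. This follows from \eqref{a0} if $\alpha\in\Ag_0$, and from \eqref{err} if $\alpha\in\Ag_1$.

Complete each surface by adding its apex, if any, and the tip and the two sides of each slit. A point $x\in X$ has finitely many preimages in the completed surfaces. Near $x$, the function $Ub$ is the sum of the contributions of small neighbourhoods of these preimages.

Suppose first that $x$ is not a vertex. A contribution can fail to be smooth in two ways.
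\begin{itemize}
\item The preimage is a point $(r,\pm\pi)$ on a side of a slit $\alpha$. It contributes $h_\alpha$ on one side of a geodesic through $x$, and nothing on the other side.
\item The preimage is a point $(r,\theta_\alpha\pm\pi)$ of $\Sigma_{y_\alpha}$, where $G^La_\alpha$ is cut. For each such pair $(\alpha,\pm)$, the function $w_\alpha$ contains the negative of the same one-sided function. What is left of $w_{y_\alpha}$ is a smooth solution.
\end{itemize}
By (G1) these one-sided terms occur in pairs, and they cancel. The remaining terms are smooth solutions and the functions $-\zeta_\beta\mathcal E_\beta$ away from the slit $\beta$. The latter produce $Nb$.

Suppose next that $x=y$ is a vertex. Its preimages are the apex of $\Sigma_y$ and the tips of the slits $\alpha$ with $y_\alpha=y$. By (G1), the tip of $\alpha$ contributes $(G^La_\alpha)(r,\theta-\theta_\alpha)$. The apex contributes $w_y$. The total is
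\[
\sum_{y_\alpha=y}(E^La_\alpha)(r,\theta-\theta_\alpha),
\]
which is an $H^1$ solution near $y$.

Finally, the $w_\alpha$ have pattern $0$ and the $\mathcal E_\beta$ decay rapidly. The wave $E_0b$ has pattern $b$, which is supported near $\omega$. Outside a bounded set, $\Phi_0$ differs from the identity only on a half-strip of direction $-e_\omega$, where this pattern vanishes. The last assertion now follows from (G2).
\end{proof}

\subsection{High energy estimate}
For a function $u$ on $X$, let $Pu$ be the function on $\Omega$ which equals $u$ on the first copy plus $\sigma$ times $u$ on the second copy. By Lemma \ref{lm:U}, $PUb$ satisfies the boundary condition, solves $(H-\lam^2)PUb=PNb$, and has pattern $b$. By uniqueness,
\begin{equation}\label{final}
E(\lam)b=PU(\lam)b-R(\lam)PN(\lam)b,\qquad b\in L^2(\omega+I).
\end{equation}
Multiply \eqref{final} by $\psi_1(\lam)$ and examine the terms.

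The term coming from $E_0b$ is $p$-bounded, because $[E_0]=1$ and $P\Phi_{0*}$ is bounded in $L^p$.

Up to a rotation of the cone, the term coming from $w_\alpha$ is $P\Phi_{y_\alpha*}D^L(\lam)B_\alpha(\lam)\psi_1(\lam)$. It is $p$-bounded by Lemmas \ref{lm:cone} and \ref{lm:gamma}.

On the supports of $\psi_1$ and $\zeta_\beta$ we have $\lam\ge1$ and $r\ge d_\beta/2$. There $\rho_{\beta\alpha}(\lam r,\cdot,\cdot)$ and its derivatives are $O(\la\lam\ra^{-n}\la r\ra^{-n})$ for every $n$. Also, $\Phi_y(r,\theta)$ lies over a point $x$ with $|x|\le r+r_0$. Hence $\psi_1P\Phi_{y*}(\zeta_\beta\mathcal E_\beta)$ and $\psi_1PNb$ are finite sums of terms $F(\lam)B_\alpha(\lam)b$ with localized kernels $F$. By Lemmas \ref{lm:loc} and \ref{lm:gamma}, the remaining terms of \eqref{final} are $p$-bounded.

The circle is a finite disjoint union of arcs, each contained in $\omega+I$ for some generic $\omega$. Splitting $b$ accordingly and using Lemma \ref{lm:alg}(2), we conclude that $\psi_1E$ is $p$-bounded. Together with the low energy estimate, this proves Theorem \ref{th:1}. \qed

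\section{Proof of Theorem \ref{th:2}}\label{s:5}

We show that a curved arc acts on a fast wave packet as a lens. It is enough to treat $W_-$.

After a Euclidean motion we may assume that $O\subset\{x_1\le0\}$ and that
\[
\Omega\cap\{|x|<3r_1\}=\{x_1>-h(x_2)\}\cap\{|x|<3r_1\},\qquad h(s)=\tfrac12\kappa s^2+O(s^3),\quad\kappa>0 .
\]
Here $h$ is smooth, and $r_1\leq1$ is so small that $|h'|\le1/2$. For large $k$, let $H_k$ and $W_k$ be the Laplacian and the operator $W_-$ of the dilated domain $k\Omega$. The $L^p$ norm of $W_k$ does not depend on $k$. Near the origin the boundary is $x_1=-h_k(x_2)$, with $h_k(s)=kh(s/k)$.

Take $\phi$ with $\hat\phi\in C_0^\infty(\R^2)$. Put $\tilde\phi=e^{i\kappa x_2^2}\phi$, $\phi_t=e^{it\Delta}\phi$ and $\tilde\phi_t=e^{it\Delta}\tilde\phi$. The functions
\[
v(t)=e^{-ikx_1-ik^2t}\phi_t(2kt+x_1,x_2),\qquad\tilde v(t)=e^{ikx_1-ik^2t}\tilde\phi_t(2kt-x_1,x_2)
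\]
solve the free Schr\"odinger equation.

\begin{lemma}\label{lm:lens}
As $k\to\infty$, $\|W_kv(1)-\sigma\tilde v(1)\|_{L^2(k\Omega)}\to0$.
\end{lemma}

\begin{proof}
Let $u(t)=W_kv(t)=e^{-itH_k}W_kv(0)$ and $t_0=r_1/4$. Below, $o(1)$ refers to the norm of $L^2(k\Omega)$.

\emph{The interval $t\le-t_0$.} Let $\zeta_0$ be smooth, with $\zeta_0=0$ on $(-\infty,t_0/2]$ and $\zeta_0=1$ on $[t_0,\infty)$. Since $\hat\phi$ has compact support, non-stationary phase gives
\[
\|v(t)\|_{H^1(\{x_1<kt_0\})}=O((k|t|)^{-n})\quad\mbox{for every }n .
\]
Apply Duhamel's formula to $\zeta_0(x_1/k)v(t)$, which lies in the domain of $H_k$, starting from $t=-\infty$. This gives $u(-t_0)=v(-t_0)+o(1)$.

\emph{The interval $|t|\le t_0$.} Let $\zeta\in C_0^\infty(\{|x|<2r_1\})$ equal $1$ for $|x|\le r_1$, and put $z=\zeta(x/k)(v+\sigma\tilde v)$. Then $(i\pa_t+\Delta)z=O(k^{-n})$ in $L^2$. Let $g(t,x_2)$ be the value on $x_1=-h_k(x_2)$ of $z$ in the Dirichlet case, and of
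\[
k^{-1}(1+h_k'^2)^{-1}(\pa_1+h_k'\pa_2)z
\]
in the Neumann case.

We have $kh_k=\frac12\kappa x_2^2+O(|x_2|^3/k)$, $h_k=O(x_2^2/k)$ and $h_k'=O(|x_2|/k)$. Put $\tau=kt$. On the boundary, both $e^{ik^2t}v$ and $e^{ik^2t}\tilde v$ are therefore equal to
\[
e^{i\kappa x_2^2/2}\phi(2\tau,x_2)+O(k^{-1}).
\]
The error, with all its derivatives in $(\tau,x_2)$, is $O(k^{-1}\la(\tau,x_2)\ra^{-n})$ for every $n$. Up to errors of the same kind, $k^{-1}(\pa_1+h_k'\pa_2)$ multiplies $v$ by $-i$ and $\tilde v$ by $i$. The leading terms thus cancel for both boundary conditions, and
\[
|\pa_{\tau,x_2}^m(e^{ik^2t}g)|\le C_{m,n}k^{-1}\la(\tau,x_2)\ra^{-n}.
\]

Choose $\vartheta\in C_0^\infty(\R)$ with $\vartheta(0)=1$ in the Dirichlet case, and with $\vartheta(0)=0$, $\vartheta'(0)=1$ in the Neumann case. Put $w=g\,\vartheta(k(x_1+h_k))$. Then $z-w$ lies in the domain of $H_k$, and
\[
\|w(t)\|_2\le Ck^{-3/2},\qquad\|(i\pa_t+\Delta)w(t)\|_2\le Ck^{1/2}\la kt\ra^{-2}.
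\]
The integral of the last bound in $t$ is $O(k^{-1/2})$.

At time $-t_0$ the packet $\tilde v$ is centred inside $kO$, at distance of order $k$ from the boundary. The same is true of $v$ at time $t_0$. Hence $z(-t_0)=v(-t_0)+o(1)$ and $z(t_0)=\sigma\tilde v(t_0)+o(1)$. Duhamel's formula for $z-w$ gives $u(t_0)=\sigma\tilde v(t_0)+o(1)$.

\emph{The interval $t_0\le t\le1$.} Here $\|\tilde v(t)\|_{H^1(\{x_1<kt_0\})}=O(k^{-n})$, since $\tilde\phi_t$ is bounded in the Schwartz space. Duhamel's formula for $\zeta_0(x_1/k)\tilde v(t)$ gives $u(1)=\sigma\tilde v(1)+o(1)$.
\end{proof}

Suppose now that $W_-$ is bounded in $L^p$, with norm $M$. Let $\varphi\in C_0^\infty(\R^2)$. For large $k$ the function $e^{ikx_1-ik^2}\varphi(2k-x_1,x_2)$ is supported in $k\Omega$. Pairing it with $W_kv(1)$ and letting $k\to\infty$, we obtain from Lemma \ref{lm:lens}
\[
\Big|\int\bar\varphi\,\tilde\phi_1\,dx\Big|\le M\|\varphi\|_{p'}\|\phi_1\|_p .
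\]
The functions $\phi_1$ are dense in $L^p$, so $e^{i\Delta}e^{i\kappa x_2^2}e^{-i\Delta}$ is bounded in $L^p(\R^2)$. With $D_2=-i\pa_2$ we have
\[
e^{i\Delta}e^{i\kappa x_2^2}e^{-i\Delta}=e^{i\kappa(x_2-2D_2)^2}=e^{ix_2^2/4}\,e^{4i\kappa D_2^2}\,e^{-ix_2^2/4}.
\]
Hence $e^{4i\kappa D_2^2}$ is bounded in $L^p$. Since $\kappa\ne0$, testing on Gaussians shows that $p=2$. This proves Theorem \ref{th:2}. \qed

\end{document}
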